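\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem*{question*}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pe}{\preccurlyeq}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[The spectral completion via curve shortening]{The simplicity problem for the spectral completion via curve shortening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The completion of the Hamiltonian group of a closed surface with respect to the spectral norm is not simple. We deduce this from a new property of the link spectral invariants of positive weight: once homogenized and normalized, they are locally Lipschitz for the spectral norm.
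\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(\Sigma,\omega)$ is a closed connected surface of area $1$. Given a Hamiltonian $H$, we write $\phi_H$ for its time-one map, $\bar H$ for the Hamiltonian of the inverse isotopy, and $c(H)$ for the spectral invariant of the fundamental class \cite{Sch,Oh}, with coefficients in $\Z/2$. Put $\gamma(H)=c(H)+c(\bar H)$. The spectral norm $\gamma(\phi)$ is the minimum of $\gamma(H)$ over all $H$ with $\phi_H=\phi$. It is conjugation invariant, so the completion $\hG$ of $(\Ham(\Sigma),\gamma)$ is a group. Such completions were introduced by Humili\`ere \cite{H}; see also \cite{V}.

In his solution of the displaced disks problem of B\'eguin, Crovisier and Le Roux, Seyfaddini \cite{S2} used the $C^0$ continuity of $\gamma$ \cite{S1} to extend it to the $C^0$ closure $\G$ of $\Ham(\Sigma)$. Thus $\G$ sits inside $\hG$, and $\gamma$ is a continuous conjugacy invariant on it. Floer barcodes give further invariants of this kind \cite{LSV,BHS}, and they are controlled by $\gamma$ \cite{KS}.

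The algebraic structure of $\G$ was reached by different tools. Fathi's simplicity question was answered using periodic Floer homology \cite{CGHS} and the Floer homology of links in symmetric products \cite{PS,CGHMSS}. These theories follow many interacting points at once and detect the Calabi invariant, which is discontinuous for $\gamma$. Their $C^0$ continuity is proved by fragmentation, a method which does not apply to a map that is only known to have small spectral norm.

\begin{question*}
Does the spectral norm control the link spectral invariants? Is $\hG$ simple?
\end{question*}

We recall the definitions from \cite{CGHMSS}. A \emph{link} is a union $L=L_1\cup\dots\cup L_k$ of $k\ge2$ disjoint circles such that the closures $B_j$ of the components of $\Sigma\setminus L$ are planar. Let $\tau_j$ be the number of boundary circles of $B_j$. The link is \emph{monotone}, with \emph{weight} $\eta\ge0$ and \emph{constant} $\lambda$, if
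\[
\mathrm{area}(B_j)+2\eta(\tau_j-1)=\lambda\quad\text{for all }j.
\]
Such a link has a spectral invariant $c_L(H)$ \cite[Theorem 1.13]{CGHMSS}. Our main result compares it with $c(H)$.

\begin{theo}\label{main}
Let $L$ be a monotone link with weight $\eta>0$ and constant $\lambda$. If $\gamma(H)<\eta/10$, then $|c_L(H)-c(H)|\le\lambda$.
\end{theo}

Let $\zeta_L(H)=\lim c_L(H^{\#n})/n$ and $\zeta(H)=\lim c(H^{\#n})/n$, where $\#$ is composition of Hamiltonian isotopies. The difference $\rho_L(\phi_H)=\zeta_L(H)-\zeta(H)$ depends only on $\phi_H$.

\begin{corol}\label{lip}
If $\eta>0$ and $\gamma(\phi\psi^{-1})<\eta/10$, then
\[
|\rho_L(\phi)-\rho_L(\psi)|\le(1+20\lambda/\eta)\,\gamma(\phi\psi^{-1}).
\]
Hence $\rho_L$ extends to a continuous conjugacy invariant on $\hG$.
\end{corol}

This settles the second half of the question.

\begin{theo}\label{simple}
The group $\hG$ is not simple. More precisely, the $\gamma$--limits of Hofer bounded sequences form a normal subgroup which does not contain $\G$. If $\Sigma=S^2$, then $\hG$ is not perfect, and its space of continuous homogeneous quasimorphisms is infinite dimensional.
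\end{theo}

We also obtain a spectral version of the topological invariance of the Calabi invariant \cite{GG}.

\begin{corol}\label{calabi}
Let $\phi,\psi$ be generated by Hamiltonians supported in displaceable disks. If the closures of their conjugacy classes in $\hG$ intersect, then they have the same Calabi invariant.
\end{corol}

Three comments are in order.

\noindent\textbf{1. }A smallness assumption is necessary in Theorem \ref{main}. If $L$ has a contractible component and $\lambda$ is small, then $c_L-c$ is unbounded on Hamiltonians supported near a disk of area $\lambda$, and these have $\gamma\le3\lambda$. For many parallel circles on $S^2$ the weight $\eta$ is close to $\lambda/2$, so the threshold then has the right order.

\noindent\textbf{2. }Combined with the estimate of \cite{S1}, Corollary \ref{lip} reproves the $C^0$ continuity of $\rho_L$, with a H\"older modulus. Theorem \ref{simple} implies that $\G$ is not simple \cite{CGHS,CGHMSS}.

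\noindent\textbf{3. }The proof consumes part of the weight $\eta$. It gives no continuity statement for links of weight $0$ or for the invariants of periodic Floer homology, and we leave these cases open.

\section{Proof of Theorem \ref{main}}

We deform the area form so that the bigons between $L$ and $\phi_H(L)$ shrink at unit speed, and we remove each one just before it disappears. This is a combinatorial imitation of curve shortening. It untangles the two links in a time comparable to $\gamma(H)$. If the weight is lowered at unit speed as well, the link spectral invariant is almost unaffected. Successive removal of bigons was related to barcodes by Dietzsch \cite{D}, for a fixed area form. The simultaneous deformation of $\omega$ and $\eta$ is the new ingredient.

Fix $\sigma$ with $\gamma(H)<\sigma<\eta/10$. Some $B_j$ is not a disk, so $20\sigma<2\eta<\lambda$. Adding a constant to $H$, we arrange that
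\[
0\le c(H)=c(\bar H)<\sigma/2.
\]
By continuity we may assume that $H$ is nondegenerate and that $\phi_H(L)$ is transverse to $L$. Call an embedded circle \emph{large} if it bounds no disk of area less than $\lambda$. The components of $L$ are large, because an innermost disk has area $\lambda$.

\subsection{Floer complexes of circles}

Let $A,B$ be large circles which are equal or disjoint, and let $K$ be a Hamiltonian with $\phi_K(B)$ transverse to $A$. We identify the points of $A\cap\phi_K(B)$ with the chords of $K$ from $B$ to $A$. A \emph{capping} of a chord is a homotopy to a reference path, chosen once in each homotopy class. Cappings are identified when they differ by zero in $H_2(\Sigma,A\cup B)$. If $A=B$, the class of the constant paths is called \emph{trivial}, and its reference path is constant.

A capped point has an action $\A$ and a degree. In the trivial class we normalize the degree so that the maximum and minimum of a small function on $A$ have degrees $1$ and $0$. Let $C=C(A,B;K)$ be the $\Z/2$--vector space spanned by the capped points. All linear maps below commute with recapping. We write $X\pe b$ if every term of the map $X$ raises the action by at most $b$.

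Fix a cutoff $E\in(10\sigma,\lambda/2)$. The differential $\partial$, and every other Floer operation on these complexes, counts only the rigid curves of energy less than $E$. There is no bubbling at these energies. So each generator is sent to a finite sum, and the usual identities hold up to terms of total energy at least $E$.

Let $C^0=0$ if $A\ne B$. If $A=B$, let $C^0$ be spanned by all recappings of two copies $m^+,m^-$ of the constant path, with action $0$ and degrees $1,0$. The next lemma is the method of filtered continuation elements, as used by Kislev and Shelukhin for their version of Chekanov's theorem \cite{KS}.

\begin{lemma}\label{KS}
If $K$ is close enough to $H$, there are maps $f:C^0\to C$ and $g:C\to C^0$ of degree $0$, and $h:C\to C$ of degree $1$, such that $f,g\pe\sigma/2$, $h\pe\sigma$, and
\[
\partial f,\quad g\partial,\quad gf-\Id,\quad fg-\Id-[\partial,h]\ \pe\ -9\sigma.
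\]
If $f_1,f_2$ come from two choices of $K$ and of Floer data, and $\kappa$ is the continuation map, then $\kappa f_1-f_2-\partial j\pe-9\sigma$ for some $j\pe\sigma$.
\end{lemma}

\begin{proof}
Up to an arbitrarily small change of actions, $C^0$ is the complex of a small Hamiltonian with two critical points on $A$. Its differential vanishes, since the two small strips cancel. Fix Hamiltonian Floer cycles $\alpha$ for $H$ and $\beta$ for $\bar H$ which represent the fundamental class and have action less than $\sigma/2$. Define $f$ and $g$ by counting strips with an interior puncture asymptotic to $\alpha$ and $\beta$ respectively, for perturbation data of small curvature. A curve of energy $a$ then raises the action by less than $\sigma/2-a$. This gives the bounds on $f,g,\partial f,g\partial$.

Letting two punctures collide shows that $fg$ and $gf$ are homotopic to the operators defined by the pair of pants products of $\alpha$ and $\beta$. In the complex of a small perfect Morse function on $\Sigma$, these products equal the unit, whose operator is homotopic to the identity. In all these homotopies a curve of energy $a$ raises the action by less than $\sigma-a$. The error terms have $a\ge E>10\sigma$. The last assertion follows in the same way from a homotopy of the perturbation data, with $\alpha$ fixed.
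\end{proof}

From now on $K$ is always close enough to $H$ for this lemma to apply, and $|K-H|<\sigma/20$. Take $A=B$ and restrict to the trivial class. Recapping is by the disks that $A$ bounds. The recappings of degree zero form a group $\Gamma$. On the sphere it is generated by the difference of the two disks, and otherwise it is trivial.

A \emph{model} on $A$ consists of a point $p$, maps $\pi:C_1\to F$ and $\iota:F\to C_1$, where $F$ is spanned by the degree one cappings of $p$, and a map $N:C\to C$ of degree $1$, such that
\begin{equation}\label{model}
\pi,\iota\pe\sigma,\qquad N\pe3\sigma,\qquad \pi\partial\pe-7\sigma,\qquad \iota\pi-\Id-[\partial,N]\pe-7\sigma\ \text{ on }C_1.
\end{equation}
It is \emph{$\eps$--sharp} if $\pi,\iota\pe\eps$.

\begin{lemma}\label{carrier}
For every model, $\pi f(m^+)$ has a unique term $\hat p$ of maximal action, called the \emph{carrier}. For an $\eps$--sharp model, $|\A(\hat p)|\le\sigma/2+\eps$. If two models on $A$, for possibly different $K$, have carriers $\hat p_1,\hat p_2$, then $\hat p_2$ occurs in $\pi_2\kappa\iota_1(\hat p_1)$.
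\end{lemma}

\begin{proof}
Both $C_1^0$ and $F$ are free of rank one over the domain $(\Z/2)[\Gamma]$. For a map between such modules, define the leading part to be the sum of the terms which raise the action most. Leading parts multiply under composition.

By Lemma \ref{KS} and \eqref{model}, we have $(g\iota)(\pi f)-\Id\pe-5\sigma$. So the leading parts of $g\iota$ and $\pi f$ are mutually inverse, and each is a single term. The first two assertions follow, and also $\A(\hat p)\ge-3\sigma/2$ for any model. The same estimates, with $\kappa\pe\sigma/10$, give
\[
\pi_2f_2-(\pi_2\kappa\iota_1)(\pi_1f_1)\pe-3\sigma.
\]
Hence the leading part of $\pi_2\kappa\iota_1$ sends $\hat p_1$ to $\hat p_2$.
\end{proof}

\subsection{Shortening}

Let $Z$ be a finite union of disjoint large circles, with $Z'=\phi_K(Z)$ transverse to $Z$. The curves of $Z'$ will be moved, and $A'$ always denotes the current position of $\phi_K(A)$. We call the points of $Z\cap Z'$ \emph{vertices}, and the components of $\Sigma\setminus(Z\cup Z')$ \emph{regions}. The Euler measure of a region is $e(R)=\chi(R)-\frac14\#\{\text{corners of }R\}$, and we extend $e$ linearly to sums of regions.

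A strip or cylinder in $\Sym^n(\Sigma)$, with boundary on products of components of $Z$ and of $Z'$, determines such a sum $D$. Its Maslov index $\mu$ and its intersection number $\Delta$ with the diagonal satisfy
\begin{equation}\label{index}
\mu=2e(D)+\Delta;
\end{equation}
see \cite{R,Li}. For $n=1$ this reads $\mu=2e(D)$, and is the Gauss--Bonnet formula for a metric in which the curves are orthogonal geodesics. The term $\Delta$ comes from the branching of $\Sigma^n\to\Sym^n(\Sigma)$.

Choose area forms $\omega_t$, $0\le t\le2\sigma$, starting at $\omega$, so that each region $R$ loses area at the rate $2e(R)$. Only bigons and disks without corners shrink. A disk bounded by one of the circles has area at least $\lambda-2t>\lambda/2$, so only a bigon can disappear. When this is about to happen, pause at a moment when the disappearing bigons have area $\delta$ and all other regions have larger area. Pick a disappearing bigon, and let $R_1,R_2$ be the regions opposite to it at its two corners.

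\smallskip
\noindent\emph{Removal.} Suppose that $R_1\cup R_2$ has area greater than $\delta$. Push the $Z'$--side of the bigon just across its $Z$--side. Compensate for the area by pushing the adjacent edges of $Z'$ into $R_1\cup R_2$. This removes two vertices and creates none. It is achieved by a Hamiltonian $G$ for $\omega_t$, with $|G|\le2\delta$, which vanishes near the remaining vertices and the other components of $Z'$.

\smallskip
\noindent\emph{Freezing.} Otherwise $R_1=R_2$ is a bigon of area $\delta$, and the two circles through its corners contain no other vertices. We call this pair of circles, and its two vertices, \emph{frozen}. From now on we keep the areas of the two bigons constant, and we do not count frozen vertices as corners when prescribing the rates for other regions.

\smallskip
After either step we continue. For every sum of regions $D$ we have
\begin{equation}\label{rate}
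\frac{d}{dt}\,\omega_t(D)=-2e(D)+\frac12\sum_{v\text{ frozen}}s_v(D),
\end{equation}
where $s_v(D)$ is the alternating sum of the four multiplicities of $D$ around $v$. It vanishes unless $D$ has a corner at $v$. In particular, disks bounded by the circles still lose area at the rate $2$. So only bigons with unfrozen corners can disappear, and there is still no bubbling below the energy $E$.

The number of steps is at most the initial number $n_0$ of vertices. Given $\eps>0$ with $3(n_0+1)\eps<\sigma$, we choose the successive values of $\delta$ with sum less than $\eps/2$. There is an interval $[t',t'+3\eps]\subset[\sigma,2\sigma]$ containing no step. We stop at $t_*=t'+3\eps$.

\begin{prop}\label{short}
At time $t_*$, each component $A$ of $Z$ meets $Z'$ in exactly two points. They lie on $A'$, belong to the trivial class, and are the corners of two regions which are bigons and across which $A'$ can be isotoped to $A$. One of the two points supports an $\eps$--sharp model on $A$. Its maps $\pi,\iota$ are compositions of the continuation maps of the removals, and it satisfies \eqref{model} with strict inequalities.
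\end{prop}

\begin{proof}
Fix components $A,B$ of $Z$. By the usual change of variables, $C=C(A,B;K)$ is the Floer complex of the pair $(A,B')$ at time $0$. At later times the complex of this pair is spanned by the cappings of the remaining points, and we keep their original actions $\A$. Changing the area form does not change the holomorphic strips. By \eqref{index} and \eqref{rate}, the action for $\omega_t$ is $\A-t\deg$, up to a constant, as long as $(A,B')$ is not a frozen pair.

In terms of $\A$, the differential at time $t$ is therefore $\pe-t$. A removal at time $t$ gives continuation maps $\pe2\delta$ in both directions, which are inverse up to homotopies $\pe t+4\delta$. If the pair becomes frozen, neither curve moves again and we leave its complex as it is.

Let $(C^*,\partial^*)$ be the last complex. By composition we get $\pi:C\to C^*$ and $\iota:C^*\to C$, both $\pe\eps$, which are chain maps up to terms $\pe\eps-10\sigma$. We also get $N,N'\pe t'+2\eps$ with
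\[
\iota\pi-\Id-[\partial,N],\qquad \pi\iota-\Id-[\partial^*,N']\ \pe\ t'+2\eps-10\sigma<-7\sigma.
\]

Suppose first that $A=B$. Lemma \ref{KS} gives $g\iota\pi f-\Id\pe-5\sigma$. Hence $A\cap A'$ still contains points of both parities in the trivial class. It follows that every frozen pair has the form $(A,A')$.

Next, let $(A,B')$ be any pair which is not frozen. Then $\partial^*\pe-t_*$, and $\pi fg\iota-\Id$ equals $[\partial^*,N'+\pi h\iota]$ up to terms $\pe-7\sigma$. Thus
\[
\pi fg\iota-\Id\pe-\eps.
\]
Record a term which raises the action by $b$ as $T^{-b}$, and forget the cappings. Our maps become finite matrices over the Novikov field, indexed by intersection points. The matrix of $\pi fg\iota$ is invertible and factors through $C^0$. So $A\cap B'$ is empty if $A\ne B$, and has at most two points if $A=B$. A frozen pair has two points by definition. This proves the assertions about the number and the class of the vertices.

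To find the bigons, lift the whole isotopy from $Z$ to $Z'$ to the universal cover. Let $\tilde A$ be a lift of $A$, let $U$ be one of its sides, and let $\tilde A',U'$ be their images. Since the vertices are in the trivial class, $\tilde A$ and $\tilde A'$ meet each other and no other lifted curves. They are circles crossing twice, or periodic lines crossing twice per period. In both cases the symmetric difference of $U$ and $U'$ consists of bigons. Any other pair $\tilde B\cup\tilde B'$ is connected, and $\tilde B\subset U$ if and only if $\tilde B'\subset U'$. So it avoids these bigons, which therefore project to regions.

It remains to bound $\pi\partial$ on $C_2$. In each degree where $C^*$ is nonzero it has rank one over $(\Z/2)[\Gamma]$. There the leading part of $\pi f$ is inverse to that of $g\iota$, so it raises the action by at least $-\sigma/2-\eps$. Since $\partial^*\pi f\pe\eps-9\sigma$, we get $\partial^*\pe2\eps-17\sigma/2$. Hence $\pi\partial\pe3\eps-17\sigma/2<-7\sigma$.
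\end{proof}

We make one more generic assumption on $H$: for each component $B$ of $L$, degree one cappings of distinct points in the trivial class have distinct actions. Unless $B$ divides the sphere into equal areas, all the degree one capped points then have distinct actions, separated by a positive gap. By Lemma \ref{carrier} we obtain the following.

\smallskip
\noindent$(*)$ \emph{For such a $B$ and small $\eps$, all $\eps$--sharp models on $B$ have the same carrier. This includes models for Hamiltonians $K$ which are sufficiently $C^\infty$--close to $H$ and equal to $H$ near the chords from $B$ to $B$.}

\subsection{The carriers are unlinked}

Let $\hat x,\hat y$ be capped chords of the same Hamiltonian, in the trivial classes of disjoint circles $A,B$. Their cappings form a map $[0,1]^2\to\Sigma\times\Sigma$ whose boundary avoids the diagonal. Let $\ell(\hat x,\hat y)$ be its intersection number with the diagonal.

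The chord $y$ is a stationary solution of Floer's equation, and of any continuation equation in which the Hamiltonian does not vary near $y$. Graphs of two solutions intersect positively. So, with the appropriate orientation of $[0,1]^2$, such continuation maps do not increase $\ell(\cdot,\hat y)$. For the relation between linking and spectral invariants of periodic orbits, compare \cite{CG}.

\begin{prop}\label{unlinked}
Apply Proposition \ref{short} with $Z=L$, $K=H$ and $\eps$ small. Then the carriers $\hat p,\hat q$ on two different components $A,B$ satisfy $\ell(\hat p,\hat q)=0$.
\end{prop}

\begin{proof}
\emph{Case 1: $A$ and $B$ are contractible and cobound an annulus.} This covers the sphere. At most one of the circles divides the sphere into equal areas, so we may assume that $(*)$ applies to $B$. Foliate the annulus by circles $A_s$, with $A_0=A$ and $A_1=B$. They are all large.

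For $s<1$, consider Hamiltonians $K$ as in $(*)$. Call a model on $A_s$ \emph{good} if $\pi$ and $\iota$ do not increase $\ell(\cdot,\hat q)$. Good models exist. Indeed, apply Proposition \ref{short} to $A_s\cup B$ and a generic such $K$. By $(*)$ the carrier on $B$ is $\hat q$. So $q$ is never removed, the removal Hamiltonians vanish near $q$, and the model on $A_s$ is good. For the same reason, the model on $A_0$ obtained from $L$ is good. By Lemma \ref{carrier}, used in both directions, the carriers of all good models on $A_s$ have the same linking number $\ell(s)$ with $\hat q$.

We claim that $\ell(s)$ is locally constant. The argument is a form of Fukaya's trick \cite{F}. Fix $s_0$, regular Floer data, and a good model satisfying \eqref{model} strictly. Take the cutoff $E$ different from the energies of all rigid curves. Up to recapping, only finitely many curves are counted by $\partial,f,g,h$. By Gromov compactness and the implicit function theorem, they correspond bijectively to those for $A_s$ when $s$ is near $s_0$. This identifies the complexes and these maps, and preserves $\ell(\cdot,\hat q)$. The amount by which each term raises the action varies continuously. So the same $\pi,\iota,N$ form a good model on $A_s$, with the corresponding carrier. This proves the claim.

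Now let $s$ be close to $1$. The same argument transports a sharp model from $B$ to $A_s$. Its carrier is the capped chord $\hat q_s$ close to $\hat q$. The gap in the actions persists, so $(*)$ holds for $A_s$, and $\ell(s)=\ell(\hat q_s,\hat q)$.

To compute this number, trivialize $T\Sigma$ over the capping of $q$ so that $TB$ is horizontal along the part of the boundary lying in $B$, with $A_s$ above $B$. Since $\hat q$ has degree $1$, the linearized flow turns the positive horizontal direction through a total angle $\vartheta$ with $|\vartheta|<\pi$. As $s\to1$, the rescaled difference between $q_s$ and $q$ converges to a solution $v(t)$ of the linearized flow, with $v(0)$ and $v(1)$ in the upper half plane. The number $\ell(\hat q_s,\hat q)$ is, up to sign, the winding number of $v$ closed up in that half plane. The argument of $v$ starts in $(0,\pi)$ and ends in $(\vartheta,\vartheta+\pi)\subset(-\pi,2\pi)$. So it ends in $(0,\pi)$, and $\ell(s)=0$.

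\smallskip
\emph{Case 2: one of the circles is noncontractible, or $\Sigma\ne S^2$ and they bound disjoint disks.} Choose $Z\supset A\cup B$ as follows. If, say, $A$ is noncontractible, let $Z=L$. Otherwise add to $A\cup B$ the two boundary circles of a noncontractible annulus which contains the disk of $A$ and avoids that of $B$. By $(*)$, shortening this $Z$ for a generic $K$ gives the same carriers $\hat p,\hat q$.

Follow the isotopy of $K$ by the removals and then by an isotopy across the final bigons which fixes the vertices. Lift the result to an isotopy $\psi_r$ of the plane $\tilde\Sigma$. Its endpoint preserves every lift of every component of $Z$, together with its sides.

Fix a lift of the capping of $p$, with boundary on $\tilde A$. Then $\ell(\hat p,\hat q)$ is a sum of winding numbers of loops of pairs of distinct points, one for each lift of the capping of $q$. Each loop is the trajectory of a pair under $\psi_r$, closed up in some $\tilde A\times\tilde B$. By the choice of $Z$, a noncontractible component has a lift with sides $V,W$ such that $\tilde A\subset\overline V$ and $\tilde B\subset W$.

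The set $\overline V\times W$ is contractible and avoids the diagonal. So the trajectories of all its points $(x,y)$, closed up inside it, have the same winding number. Replace $y$ by its image under a high power of a deck transformation preserving $W$. The loops traced by the two points are then far apart, and the winding number is $0$.
\end{proof}

\subsection{End of the proof}

We use the following facts from the construction of $c_L$ in \cite[Section 6]{CGHMSS}. The components of $L$ and of $L'=\phi_H(L)$ define tori $\Sym(L),\Sym(L')\subset\Sym^k(\Sigma)$.

\begin{enumerate}
\item[i.] The link Floer complex is generated by the capped intersection points of these tori. Its differential counts strips for a generic path of nearly symmetric almost complex structures, which may be taken close to the integrable one.
\item[ii.] The action is the usual one for the sum of $H$ over the $k$ coordinates, with $\omega+\eta\Delta$ in place of $\omega$. On differences of cappings, $\omega+\eta\Delta=\frac\lambda2\mu$.
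\item[iii.] The number $k\,c_L(H)$ is the spectral value of the unit, a nonzero class. It has degree $k$ in our normalization.
\item[iv.] Moving $L'$ by a Hamiltonian $G$ induces an isomorphism on homology which changes spectral values by at most $k\max|G|$.
\end{enumerate}

By (ii), the number $a(x)=\mathrm{action}-\frac\lambda2\deg$ depends only on the intersection point $x$. We may therefore forget the cappings and work in a finite dimensional complex graded by $\Z/2$. Let $\nu$ be the minimum, over cycles representing the unit, of the largest value of $a$ on their terms. Then
\[
k\,c_L(H)=\nu+k\lambda/2.
\]
Shorten $(L,L')$, and let $p=(p_1,\dots,p_k)$ be formed by the points underlying the carriers. It is a generator at every stage. We follow the quantity $\nu-a(p)$ through the process.

At time $t$, the piece $B_j$ has lost the area $2t(2-\tau_j)$. Hence $L$ is monotone for $\omega_t$, with
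\[
\eta_t=\eta-t>0,\qquad\lambda_t=\lambda-2t.
\]
Also, $L'$ remains Hamiltonian isotopic to $L$. Indeed, the cylinder swept out by each component has Maslov index $0$, so by \eqref{index} and \eqref{rate} its area remains $0$. Moser's argument then deforms the isotopy into a symplectic one whose flux vanishes on the components of $L$, and this flux can be cancelled by an isotopy preserving $L$. So the above facts apply at all times.

Between two steps, one path of almost complex structures close to the integrable one serves for all the forms $\omega_t$. The complex is then constant, and we keep the same homology class. If a strip from $x$ to $p$ determines the sum of regions $D$, then
\[
a(x)-a(p)=\omega_t(D)+(\eta-t)\Delta-(\lambda/2-t)\mu.
\]
By \eqref{index} and \eqref{rate}, its derivative is
\[
-2e(D)-\Delta+\mu+\frac12\sum_{v\text{ frozen}}s_v(D)=\frac12\sum_{v\text{ frozen}}s_v(D).
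\]
There are at most $2k$ frozen vertices, and $|s_v(D)|\le1$. So between the steps $\nu-a(p)$ changes by at most $2k\sigma$ in total. At a removal we transport the class by (iv). The Hamiltonian vanishes near the points $p_i$, so the removals contribute at most $k\eps$ in total.

At time $t_*$, two generators which differ in one coordinate are joined by a bigon with $\mu=1$ and $\Delta=0$. It lies in one piece $B_j$, so its area is at most $\lambda_{t_*}$. The values of $a$ at these generators thus differ by at most $\lambda/2$. Since $\nu$ is the value of $a$ at some generator, $|\nu-a(p)|\le k\lambda/2$ at time $t_*$. At time $0$ we conclude that
\[
|\nu-a(p)|\le k(\lambda/2+2\sigma+\eps).
\]

Finally, cap $p$ by the product of the carriers $\hat p_i$. By Proposition \ref{unlinked}, this capping has intersection number $2\sum_{i<j}\ell(\hat p_i,\hat p_j)=0$ with the diagonal. So its degree is $k$ and its action is $\sum\A(\hat p_i)$. Therefore
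\[
\Big|c_L(H)-\frac1k\sum_i\A(\hat p_i)\Big|\le\frac\lambda2+2\sigma+\eps.
\]
We have $|\A(\hat p_i)|\le\sigma/2+\eps$ by Lemma \ref{carrier}, and $0\le c(H)<\sigma/2$. Hence
\[
|c_L(H)-c(H)|\le\lambda/2+3\sigma+2\eps<\lambda.
\]
This proves Theorem \ref{main}.\qed

\subsection{Extending $\rho_L$ to $\hG$}

By \cite[Theorem 1.13]{CGHMSS}, the invariant $c_L$, like $c$, is subadditive and commutes with adding functions of time. On Hamiltonians of mean zero it depends only on the class in the universal cover of $\Ham(\Sigma)$. Moreover,
\begin{equation}\label{control}
\frac1k\sum_i\int_0^1\min_{L_i}H_t\,dt\le c_L(H)\le\frac1k\sum_i\int_0^1\max_{L_i}H_t\,dt.
\end{equation}
Since $\pi_1(\Ham(\Sigma))$ is finite, $\rho_L$ is well defined on $\Ham(\Sigma)$. It is conjugation invariant and $1$--Lipschitz for Hofer's metric. We also use the standard fact that $c$ is bounded on Hamiltonians supported in a given displaceable disk, so that $\zeta$ vanishes on them \cite{EP,U}.

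\begin{proof}[Proof of Corollary \ref{lip}]
We adapt the usual passage from local boundedness to continuity for quasimorphisms; see \cite{EPP}. Let $H$ generate $\psi$, and let $G$ generate $\phi\psi^{-1}$ with $\gamma(G)=\gamma(\phi\psi^{-1})=d>0$. Let $m\ge1$ be the largest integer with $md<\eta/10$, so that $m\ge\eta/(20d)$. By Theorem \ref{main}, a product of $m$ conjugates of $G$ has $c_L\le m\,c(G)+\lambda$. Now $(G\#H)^{\#n}$ is, in the universal cover, a product of $n$ conjugates of $G$ with $H^{\#n}$. Subadditivity gives
\[
\zeta_L(G\#H)\le\zeta_L(H)+c(G)+\lambda/m,\qquad \zeta(G\#H)\ge\zeta(H)-c(\bar G).
\]
So $\rho_L(\phi)-\rho_L(\psi)\le d+\lambda/m\le(1+20\lambda/\eta)d$. Exchanging $\phi$ and $\psi$ completes the estimate, and a uniformly continuous function extends to the completion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
We follow the finite energy strategy of \cite{CGHS}. Let $\mathcal F\subset\hG$ be the set of $\gamma$--limits of Hofer bounded sequences. Both metrics are bi-invariant, so $\mathcal F$ is a normal subgroup containing $\Ham(\Sigma)$. By Corollary \ref{lip}, every $\theta\in\mathcal F$ satisfies $\sup_L|\rho_L(\theta)|<\infty$, where $L$ ranges over the monotone links of positive weight.

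Every small disk $D$ contains a component of such a link. To see this, let $g$ be the genus. Cut $\Sigma$ along $g+1$ circles into two planar pieces, and add the boundaries of $m$ disjoint disks in the first piece. Give each disk the area $\lambda$, and give the two remaining pieces the areas $\lambda-2\eta(g+m)$ and $\lambda-2\eta g$. For small $\eta>0$ these areas are positive, and their sum is $1$ for some $\lambda$ close to $1/(m+2)$. For large $m$, a Hamiltonian diffeomorphism moves one of the disks into $D$. Let $H$ be supported very near its boundary and equal to a constant $T$ on it. By \eqref{control}, $\rho_L(\phi_H)=T/k$. So $\rho_L$ is unbounded on the maps supported in $D$.

We now choose inductively disjoint disks $D_i$ with diameters tending to $0$, links $L^i$, and maps $\phi_i$ supported in $D_i$. Put $\theta_i=\phi_1\cdots\phi_i$. By the $C^0$ continuity of $\gamma$ and Corollary \ref{lip}, we can take $D_i$ so small that, whatever $\phi_i$ is,
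\[
|\rho_{L^j}(\theta_i)-\rho_{L^j}(\theta_{i-1})|\le2^{-i}\quad\text{for all }j<i.
\]
By the previous paragraph and the Hofer Lipschitz property, we can then choose $L^i$ and $\phi_i$ with $\rho_{L^i}(\theta_i)\ge i+1$. The maps $\theta_i$ converge uniformly, and hence in $\hG$, to some $\theta\in\G$. It satisfies $\rho_{L^i}(\theta)\ge i$ for all $i$, so $\theta\notin\mathcal F$.

On the sphere, the functions $\rho_L$ are homogeneous quasimorphisms whose defects are bounded independently of $L$; see \cite[Theorem 7.6]{CGHMSS} and \cite{EP}. The same holds for their extensions. They are therefore uniformly bounded on any given product of commutators, and $\theta$ is not such a product. Lastly, by homogeneity and Corollary \ref{lip}, any finite collection of the $\rho_L$ vanishes on the maps supported in a sufficiently small disk, while some other $\rho_L$ does not. So they span an infinite dimensional space.
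\end{proof}

\begin{proof}[Proof of Corollary \ref{calabi}]
Take an equidistributed sequence of links $L^m$ in the sense of \cite[Section 3.1]{CGHMSS}, and change the areas slightly so that all the weights are positive. By \cite[Theorem 1.1]{CGHMSS}, $c_{L^m}(H)\to\int_0^1\!\int_\Sigma H_t\,\omega\,dt$ for every $H$. Subadditivity gives $-c_L(\bar H)\le\zeta_L(H)\le c_L(H)$, so $\zeta_{L^m}(H)$ has the same limit. If $H$ is supported in a displaceable disk, then $\zeta(H)=0$, and $\rho_{L^m}(\phi_H)$ converges to the Calabi invariant of $\phi_H$. By Corollary \ref{lip}, each $\rho_{L^m}$ is constant on the closure of a conjugacy class in $\hG$, and so takes the same value on $\phi$ and $\psi$.
\end{proof}

\end{document}
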